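\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,mathtools,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\udiv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\R}{\mathbb R}
\newcommand{\bk}{\mathbf k}
\newcommand{\bm}{\mathbf m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title{Finite-time blow-up for an inviscid and non-diffusive Oldroyd-B model in two dimensions with a smooth body force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
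Elgindi and Rousset proved global regularity, for data of any size, for a two-dimensional inviscid Oldroyd-B model with stress diffusion. Tu, Wang and Wen asked whether this remains true without diffusion, and proved it for small data. We show that large-data global regularity fails for the non-diffusive model when a smooth body force is admitted. For all values of the physical coefficients, we construct smooth compactly supported initial data and a smooth compactly supported force for which both the velocity and the stress become unbounded in finite time. The force acts only in the momentum equation, is as small as we wish in any given $C^k$ norm, and vanishes to infinite order at the blow-up time. The singularity is a ring that collapses onto a circle. It is driven by an infinite sequence of high-frequency elastic waves, each of which is first amplified and then reabsorbed by the mean stress. The unforced problem is not settled here.
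\end{abstract}

\section{Introduction}
Viscoelastic fluids are modelled by coupling the equations of an incompressible fluid to an evolution law for an elastic stress. A basic question is whether this coupling can create singularities in two dimensions, where the Euler equations alone cannot. We study it for the Oldroyd-B type model
\begin{equation}\label{OB}
\begin{cases}
\partial_tu+(u\cdot\nabla)u+\nabla p=K\udiv\tau+F,\\
\partial_t\tau+(u\cdot\nabla)\tau+\beta\tau=\alpha\mathbb D(u),\\
\udiv u=0,\qquad (u,\tau)(x,0)=(u_0,\tau_0)(x),
\end{cases}
\end{equation}
in $\R^2$. Here $u$ is the velocity, $p$ the pressure, $\tau$ the symmetric stress tensor, $\mathbb D(u)=\frac12(\nabla u+\nabla u^T)$, and $F$ is a given body force.

Let us recall what is known. For $F=0$, \eqref{OB} is the case $\nu=\mu=0$, $Q=0$ of the system
\begin{equation}\label{OBfull}
\begin{cases}
\partial_tu+(u\cdot\nabla)u+\nabla p-\nu\Delta u=K\udiv\tau,\qquad \udiv u=0,\\
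\partial_t\tau+(u\cdot\nabla)\tau-\mu\Delta\tau+\beta\tau=Q(\nabla u,\tau)+\alpha\mathbb D(u),
\end{cases}
\end{equation}
which goes back to Oldroyd (\cite{Ol}). The bilinear form $Q$ describes rotation and stretching of the stress. For $\nu>0$ and $\mu=0$, we refer to Guillop\'e and Saut (\cite{GS}) and Chemin and Masmoudi (\cite{CM}) for local and small global strong solutions, and to Lions and Masmoudi (\cite{LM}) for large weak solutions in the corotational case. For $\nu,\mu>0$, Constantin and Kliegl (\cite{CK}) obtained large global strong solutions in two dimensions. In the inviscid case, Elgindi and Rousset proved the following.

\begin{pro}[Theorem 1.1, \cite{ER}]\label{ER}
Let $\nu=0$, $Q=0$, $\mu>0$ and $s>2$. Every datum $(u_0,\tau_0)\in H^s(\R^2)$ with $\udiv u_0=0$ and $\tau_0$ symmetric generates a unique solution of \eqref{OBfull} in $C([0,\infty);H^s(\R^2))$.
\end{pro}

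Small solutions of the inviscid system with full or fractional stress diffusion are studied in \cite{CWZZ,CLYY,MWY}, among other works. In real fluids $\mu$ is extremely small (\cite{BAB}). For this reason Tu, Wang and Wen (\cite{TWW}) asked whether the solutions of Proposition \ref{ER} are still global when $\mu=0$. They proved that this is so for data small in $H^3$, and found the decay rates. To our knowledge, neither global regularity nor blow-up has been proved for large smooth solutions of \eqref{OB}, with or without a smooth force.

\subsection{Main results}
We give a negative answer to the large-data question in the formulation that admits a smooth force.

\begin{theorem}\label{main}
Let $\alpha,K>0$, $\beta\ge0$, $k\in\mathbb N$ and $\epsilon_0>0$. There exist a time $T>0$, data $(u_0,\tau_0)\in C_c^\infty(\R^2)$ with $\udiv u_0=0$ and $\tau_0$ symmetric, and a force
\[
F\in C_c^\infty(\R^2\times[0,\infty)),\qquad \|F\|_{C^k}\le\epsilon_0,\qquad F=0\ \text{ for }t\ge T,
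\]
such that \eqref{OB} has a solution $(u,\tau)\in C^\infty(\R^2\times[0,T))$ with the following properties.
\begin{enumerate}[i)]
\item It is supported in a fixed annulus, is bounded in $L^2$, and extends smoothly to $t=T$ away from the circle $|x|=1$.
\item There are constants $C,\gamma>0$ such that, for $0\le t<T$,
\begin{equation}\label{rate}
\|u(t)\|_{L^\infty}\ge\frac1C(T-t)^{-\gamma},\qquad \|\tau(t)\|_{L^\infty}\ge\frac1C(T-t)^{-\gamma}.
\end{equation}
\end{enumerate}
In particular, \eqref{OB} has no solution in $L^\infty(0,T;H^s(\R^2))$, $s>2$, with these data and this force.
\end{theorem}

\begin{rem}
The constitutive law holds exactly, with no source term. The quantities that blow up are $u$ and $\tau$ themselves, and not only their derivatives.
\end{rem}

\begin{rem}
The solutions in \cite{TWW} are obtained from $H^3$ bounds for the diffusive system that are uniform in $\mu$. For the data and force of Theorem \ref{main} no such bound can hold on $[0,T]$, since compactness would give a solution of \eqref{OB} in $L^\infty(0,T;H^3)$.
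\end{rem}

\begin{rem}
We do not prove blow-up for $F=0$, which is the case considered in \cite{TWW}, and that problem remains open. The force is used to switch waves on and off at amplitudes smaller than every power of $T-t$, and to absorb errors of the same size. Our data are large.
\end{rem}

\subsection{Main ideas}
Singularities with a regular force have been constructed by successive amplification of small high-frequency perturbations. This method is due to C\'ordoba and Mart\'inez-Zoroa (\cite{CMZ}); see Alp\"oge and Buckmaster (\cite{AB}) for the Boussinesq system with a smooth force. The work closest in spirit to ours is the construction of OpenAI (\cite{OAI}, see also Lei and Ren \cite{LR}) for the forced three-dimensional Navier--Stokes equations. There a symmetric self-similar flow is sustained by the averaged flux of oscillatory pulses, which are amplified by shear and then damped by viscosity. We use the same general scheme, together with classical short-wave asymptotics (\cite{CC,LH}). System \eqref{OB} has neither vortex stretching nor viscosity, so the amplification, the decay and the profile all need a different mechanism.

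\emph{The pulses.} Consider a thin ring with transversal coordinate $y$, tangential velocity $U(y)$ and traceless stress $z(y)=f+is$, where $s$ is the shear stress. Write $z'=\rho e^{i\psi}$ and suppose $\rho\gg U'>0$. The energy of a short elastic wave whose direction makes an angle $\eta$ with the ring grows at the approximate rate $\pm\rho\cos\eta\sin(2\eta-\psi)$. The shear $U'$ turns $\eta$ through a zero of this rate. The wave therefore has a Gaussian envelope in time: it grows from almost nothing and is then reabsorbed. It leaves behind a net flux of stress $iwe^{i\psi}$, where $w(y)\ge0$ is at our disposal.

\emph{The profile.} Many such pulses drive the mean stress by the Schr\"odinger-type law $\partial_tz=-\partial_y(iwe^{i\psi})$, in a suitable time variable. This law has no maximum principle. We find a self-similar solution with compactly supported $w$ whose amplitude tends to infinity.

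\emph{The shear.} The pulses also carry momentum, which would soon destroy the condition $\rho\gg U'>0$. The growth rate has two families of zeros, with momentum fluxes of opposite signs, and we balance one against the other. The main difficulty is that the second family degenerates where $s'=0$, and our profile has such points because an extremum of $s$ has to grow. We arrange that the profile has a plateau on which $s'=0$. We then bend the plateau slightly, so that the unbalanced momentum flux is linear in $y$ and creates no shear.

\emph{The errors.} The $n$-th pair of pulses acts on a ring of width $n^{-N}$. All equations are solved to infinite order in $1/n$. The remaining error in the constitutive law is then moved to the momentum equation, using polynomial bounds for the particle trajectories.

\medskip
The paper is organized as follows. Section \ref{S2} fixes the notation. In Section \ref{S3} we construct the profile and invert its linearization. Section \ref{S4} treats a single pulse. In Section \ref{S5} we join the pulses and prove Theorem \ref{main}.

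Throughout, $C$ denotes a positive constant independent of $n$, and $A\asymp B$ means $C^{-1}B\le A\le CB$. A prime denotes $\partial_y$.

\section{Preliminaries}\label{S2}
\subsection{Reformulation}
Put $c_0=\sqrt{\alpha K/2}$. We rescale time by $c_0$ and measure $u$, $\tau$ and $(p,F)$ in units of $c_0$, $\alpha/2$ and $c_0^2$. Then \eqref{OB} becomes, with a new $\beta\ge0$,
\begin{equation}\label{sys}
\partial_tu+u\cdot\nabla u+\nabla p=\udiv\tau+F,\qquad \partial_t\tau+u\cdot\nabla\tau+\beta\tau=2\mathbb D(u),\qquad\udiv u=0.
\end{equation}
We take $\tau$ traceless. In polar coordinates $(r,\varphi)$ we write
\[
u=Ue_\varphi+ve_r,\qquad \tau=f(e_\varphi\otimes e_\varphi-e_r\otimes e_r)+s(e_\varphi\otimes e_r+e_r\otimes e_\varphi),
\]
and set $z=f+is$ and $W=(U,z)\in\R\times\mathbb C$. A bar denotes the mean of the polar components in $\varphi$, and a tilde denotes the deviation from the mean. We have $\bar v=0$. The mean of the radial momentum equation only determines $\bar p$. For $F=0$ the other mean equations are
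\begin{equation}\label{mean}
\mathcal P\bar W+\Big(r^{-2}\partial_r\big(r^2\,\overline{\tilde v\tilde U}\big),\ r^{-1}\partial_r\big(r\,\overline{\tilde v\tilde z}\big)-2ir^{-1}\,\overline{\tilde U\tilde z}\Big)=0,
\end{equation}
where
\[
\mathcal P(U,z)=\Big(\partial_tU-\partial_rs-\frac{2s}r,\ \ \partial_tz+\beta z-\frac{2iUz}r-i\Big(\partial_rU-\frac Ur\Big)\Big).
\]
The operator $\mathcal P$ is semilinear hyperbolic. Its characteristic variables $U\mp s$ and $f$ have speeds $\pm1$ and $0$.

\subsection{Asymptotic notation}
A large integer $N\ge100$ will be fixed in Section \ref{S3}. For large \emph{real} $n$ we put
\[
\lambda=n^{-N},\qquad \theta=\frac2N,\qquad h=n^{-1/1000},\qquad L=\log n,\qquad \flat=e^{-L^2}.
\]
We consider smooth functions of $n$, of $y$ in a compact interval, and possibly of a time $t$ and a phase $\vartheta\in\R/2\pi\mathbb Z$. They need only be defined for large $n$. Given a positive function $\varpi$, we write $X=O(\varpi)$ if
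\[
|\partial X|\le C_\partial L^{C_\partial}\varpi
\]
for every finite product $\partial$ of the operators $n\partial_n$, $\partial_y$, $\partial_\vartheta$ and $(1+t^2)^{1/2}\partial_t$. Thus \emph{the symbol $O$ includes all derivatives and ignores powers of $\log n$}. We call $X$ \emph{flat} if $X=O(n^{-k})$ for all $k$. For example, $\flat$ is flat.

A positive function $\varpi$ with $\varpi=O(\varpi)$ is called a \emph{weight}. Sums, products and real powers of weights are weights. A function $g(y)\ge0$ has an \emph{exponential edge} at a point if it vanishes on one side of that point and equals $e^{-1/d(y)}$ on the other side nearby, where $d$ is smooth and has a simple zero there. Near such a point $g+\flat$ is a weight, as one sees by treating $d\ge L^{-2}$ and $d\le L^{-2}$ separately.

\begin{lemma}\label{borel}
Let $\gamma_0>0$ and let $\varpi$ be a tuple of positive functions.
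\begin{enumerate}[i)]
\item If $X_j=O(n^{-j\gamma_0}\varpi)$ for $j\ge0$, there is an $X$ with $X-\sum_{j<k}X_j=O(n^{-k\gamma_0}\varpi)$ for all $k$.
\item Let $\mathcal F$ map the class $O(\varpi)$ into itself, and suppose that for all real $k\ge0$
\[
X_1-X_2=O(n^{-k}\varpi)\quad\Longrightarrow\quad\mathcal FX_1-\mathcal FX_2=O(n^{-k-\gamma_0}\varpi).
\]
Then there is an $X=O(\varpi)$ with $X-\mathcal FX=O(n^{-k}\varpi)$ for all $k$. If two such maps differ by $O(n^{-k}\varpi)$, so do the corresponding $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $X=\sum_j\zeta(n/n_j)X_j$, where $\zeta=0$ on $(0,1)$ and $\zeta=1$ on $(2,\infty)$. Choose $n_j\to\infty$ so that the derivatives of order at most $j$ of the $j$-th term are bounded by $2^{-j}n^{-(j-1)\gamma_0}\varpi$. This proves i). For ii), apply i) to the differences of the iterates $\mathcal F^j0$. The last assertion follows by inserting the bound for $X_1-X_2$ repeatedly into $\mathcal F_1X_1-\mathcal F_1X_2+(\mathcal F_1-\mathcal F_2)X_2$.
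\end{proof}

Loss of derivatives is harmless in this lemma. All the maps used below are composed of derivatives, integrals, products, smooth functions and powers of weights. The bound for the difference of two values therefore follows from the same computation as the bound for one value, by the product rule and the mean value theorem.

\section{The self-similar profile}\label{S3}
At the $n$-th step the mean field will be $n^2W(n,y)$, where $r=1+\lambda y$. We write $z=Z'$ and $z'=\rho e^{i\psi}$. Time differentiation will correspond to the operators
\[
\cT_a=N^{-1}n\partial_n+a+y\partial_y,\qquad \partial_y\cT_{\theta-1}=\cT_\theta\partial_y .
\]
We put $\theta_j=\theta-j/(1000N)$, so that $\cT_\theta(h^jX(y))=h^j(\theta_j+y\partial_y)X$.

\subsection{The stress and the shear}
\begin{lemma}\label{profile}
Let $\theta>0$ be small enough. There are numbers $y_-<0<y_+$, a compact interval $I$ containing $[y_-,y_+]$ in its interior, and smooth functions $Z_*:I\to\mathbb C$ and $w_*:I\to[0,\infty)$ such that $Z_*''=\rho_*e^{i\psi_*}$,
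\begin{equation}\label{prof}
(\theta-1)Z_*+yZ_*'+iw_*e^{i\psi_*}=0,
\end{equation}
and the following hold.
\begin{enumerate}[i)]
\item $\rho_*>0$ and $|\psi_*|<\pi$. The function $\psi_*$ vanishes on a compact interval $P\subset(y_-,0)$, is negative to its left and is positive to its right. Moreover $|\psi_*|$ has exponential edges at the ends of $P$.
\item $w_*>0$ exactly on $(y_-,y_+)$, and $w_*$ has exponential edges at $y_\pm$.
\item If $s_*=\operatorname{Im}Z_*'$ and $s_P$ is its value on $P$, then $0<s_*(y_\pm)-s_P<y_\pm s_*'(y_\pm)/\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit the stars. It suffices to solve
\begin{equation}\label{prof1}
\theta z+yz'=-(iwe^{i\psi})',
\end{equation}
because then $Z=(yz+iwe^{i\psi})/(1-\theta)$ satisfies $Z'=z$.

\emph{Step 1. Reduction.} Write $\theta z=me^{i\phi}$ and $\psi=\phi+\chi$. Introduce a variable $\sigma$ by $\mathrm d\sigma=m\,\mathrm dy$, denote $\partial_\sigma$ by a dot, and put $q=\rho/m^2$ and $Y=my-\theta w\sin\chi$. The relation $z'=\rho e^{i\psi}$ and the imaginary and real parts of $e^{-i\psi}\times$\eqref{prof1} become
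\begin{equation}\label{prof2}
\dot m=\theta mq\cos\chi,\qquad\dot\phi=\theta q\sin\chi,\qquad\dot w=\sin\chi,\qquad qY=w\dot\chi-\cos\chi .
\end{equation}
Given \eqref{prof2}, the relation $\dot y=1/m$ is equivalent to
\begin{equation}\label{prof3}
\dot Y=1-\theta+\theta^2qw\sin\chi\cos\chi .
\end{equation}
So we need $\chi$, $w$, $Y$ and $q>0$ satisfying \eqref{prof3} and the last two equations in \eqref{prof2}. Then $m$ and $\phi$ are found by integration, with $m(0)=1$, and $y=(Y+\theta w\sin\chi)/m$.

\emph{Step 2. Choice of the angle.} We construct a smooth $\chi_0$, independent of $\theta$, equal to $0$ for $\sigma\le\sigma_-$ and to $\pi$ for $\sigma\ge\sigma_+$. Put $w_0=\int_{\sigma_-}^\sigma\sin\chi_0$. The graph of $\chi_0$ has three consecutive parts.
\begin{enumerate}[(a)]
\item We start with $w_0=e^{-1/(\sigma-\sigma_-)}$, and let $\chi_0$ increase to $\pi/4$ with $(\sigma-\sigma_-)\dot\chi_0\le\frac12$. It then equals $\pi/4$ on an interval $P_0$, at whose ends $|\chi_0-\pi/4|$ has exponential edges.
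\item After $P_0$, $\chi_0$ is convex and strictly increasing until it reaches $\pi$.
\item It then increases to $9\pi/8$, fast enough for $w_0$ to stay positive, and remains constant for a while. Finally it decreases to $\pi$ on a short interval, with $(\sigma_+-\sigma)|\dot\chi_0|\le\frac12$. We choose the length of the constant piece so that $w_0(\sigma_+)=0$, and end with $w_0=e^{-1/(\sigma_+-\sigma)}$.
\end{enumerate}
Let $g=\cos\chi_0-w_0\dot\chi_0$. On (a) we have $w_0\le(\sigma-\sigma_-)\sin\chi_0$, so $g\ge\cos\chi_0-\frac12\sin\chi_0>0$. The same argument gives $g<0$ on the last piece of (c), and $g<0$ is clear on the rest of (c). Inside (b), $\dot g=-2\dot\chi_0\sin\chi_0-w_0\ddot\chi_0<0$. Hence $g$ has exactly one zero, which is simple. After a translation, $g=-\sigma g_1$ with $g_1$ smooth and positive.

Take $(\chi,w)=(\chi_0,w_0)$, $Y=\sigma V$ and $q=g_1/V$. Then \eqref{prof3} reads
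\[
V(\sigma)=1-\theta+\theta^2\int_0^1\Big(\frac{g_1w_0\sin\chi_0\cos\chi_0}{V}\Big)(x\sigma)\,\mathrm dx .
\]
On a fixed compact neighbourhood of $[\sigma_-,\sigma_+]$ this is a contraction in $C^0$ near $V=1$, for small $\theta$. In the $k$-th derivative of the right side, $V^{(k)}$ occurs linearly with a coefficient at most $C\theta^2$, where $C$ is independent of $k$. So the iterates are bounded in every $C^k$, and $V$ is smooth.

\emph{Step 3. The plateau.} We modify this solution in $\sigma<0$, where $Y<0$ and the equations are regular. Let $\zeta_0\in C_c^\infty(\sigma_-,0)$ equal $1$ near $P_0$. Starting to the right of its support, integrate the equations for $w,Y$ to the left together with
\[
\dot\chi=\dot\chi_0-\theta\zeta_0q\sin\chi,\qquad\text{so that}\qquad q=\frac{w\dot\chi_0-\cos\chi}{Y+\theta\zeta_0w\sin\chi}.
\]
This changes $\chi,w,Y$ by at most $C\theta$ in $C^1$. On an interval between $\sigma_-$ and $\operatorname{supp}\zeta_0$, cut off $\chi-\chi_0$ and add to $\chi$ a multiple of a nonnegative bump function. Since $\cos\chi>0$ there, a multiple of size at most $C\theta$ gives $(\chi,w)=(\chi_0,w_0)$ further to the left. We continue $Y$ by \eqref{prof3}. The function $q$ remains positive.

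Now $\dot\psi=\dot\phi+\dot\chi=\dot\chi_0$ near $P_0$. Choose the constant in $\phi$ so that $\psi=\chi_0-\pi/4$ there. Elsewhere $|\psi-\chi_0+\pi/4|\le C\theta$. This gives i), ii) and the first inequality in iii). As $\theta\to0$, we have $y\to\sigma$ and $\rho\to g_1$ uniformly. Hence $s-s_P$ stays bounded while $y_\pm s'(y_\pm)$ has a positive limit, which completes iii).
\end{proof}

We now fix $N$ so that Lemma \ref{profile} applies with $\theta=2/N$. Let $y_0$ be the midpoint of $P$, and put $w_\flat=w_*+\flat$, which is a weight.

\begin{lemma}\label{shear}
After shrinking $I$ slightly, there are smooth functions $U_j(y),R_j(y)$, $j=5,6,7$, with $R_j\in C_c^\infty(y_-,y_+)$, such that $U^\sharp=\sum h^jU_j$ and $R^\sharp=\sum h^jR_j$ satisfy
\begin{equation}\label{Usharp}
\cT_\theta U^\sharp+(R^\sharp)'=h^5s_*' .
\end{equation}
Near $P$ we have $R_5=s_*-s_P$. On $P$ we have $R_6=-(y-y_0)$ and $R_7=0$. The function $(U^\sharp)'$ is a weight, $C^{-1}h^7\le(U^\sharp)'\le Ch^5$, and $(U^\sharp)'\asymp h^7$ near $P$.
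\end{lemma}
\begin{proof}
Choose $b_-\in(y_-,\min P)$ and $b_+\in(0,y_+)$. Let $U_5=0$ on $[b_-,b_+]$, and define
\[
R_5=s_*-s_P-yU_5+(1-\theta_5)\int_0^yU_5,
\]
so that $(\theta_5+y\partial_y)U_5+R_5'=s_*'$. Take $U_+$ slightly larger than $(s_*(y_+)-s_P)/y_+$. Near and beyond $y_+$, let $U_5$ solve $(\theta_5+y\partial_y)U_5=s_*'$ with $U_5(y_+)=U_+$. By Lemma \ref{profile} iii), $U_5'(y_+)>0$.

Join the two pieces so that $U_5'>0$ for $y>b_+$, with an exponential edge at $b_+$. The integral $\int_0^{y_+}U_5$ can be given any value in $(0,U_+(y_+-b_+))$. We can therefore achieve $R_5(y_+)=0$, and then $R_5=0$ near and beyond $y_+$. The left side is treated in the same way, with $U_5<0$ and $U_5'>0$.

Next let $U_6=1/\theta_6$ and $R_6=-(y-y_0)$. Let $U_7$ have positive derivative and equal $|y|^{-\theta_7}$ on $P$, and put $R_7=-\int_{y_0}^y(\theta_7+y\partial_y)U_7$. Multiply $R_6$ and $R_7$ by a function in $C_c^\infty(y_-,y_+)$ equal to $1$ near $[b_-,b_+]$, and continue $U_6,U_7$ outwards by solving $(\theta_j+y\partial_y)U_j+R_j'=0$. Then $(U^\sharp)'\asymp h^5U_5'+h^7$, and the lemma follows.
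\end{proof}

\subsection{The linearized equation}
The linearization of $\cT_{\theta-1}Z+iwe^{i\psi}$ at $(Z_*,w_*)$ is
\[
\mathcal L(Y,\hat w)=\cT_{\theta-1}Y+e^{i\psi_*}\big(i\hat w-w_*\psi[Y]\big),\qquad \psi[Y]=\rho_*^{-1}\operatorname{Im}(e^{-i\psi_*}Y''),
\]
where $Y$ is complex and $\hat w$ is real.

\begin{lemma}\label{linear}
Let $H=O(n^{-k})$ on $I$, for some real $k$.
\begin{enumerate}[i)]
\item For each $a\in\R$ there is an $X=O(n^{-k})$ with $\cT_aX=H$.
\item There are $Y=O(n^{-k})$ and $\hat w=O(n^{-k}w_\flat)$ with $\mathcal L(Y,\hat w)=H$.
\item Given a smooth real function $\psi_6$ on $P$, there are smooth $Z_6(y)$ and $w_6(y)=O(w_\flat)$ such that $\mathcal L(h^6Z_6,h^6w_6)=0$ and $\psi[Z_6]=\psi_6$ on $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
i) Choose an integer $l$ with $N(a+l)>k$, and write $H=\sum_{j<l}H_j(L)y^j+y^lH_l(L,y)$. For $j<l$ solve $(\partial_L+N(a+j))X_j=NH_j$. We integrate from $\infty$ if $N(a+j)<k$, and from a fixed $L_0$ otherwise. For the remainder take
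\[
X_l(L,y)=N\int_{L_0}^Le^{-N(a+l)(L-L_1)}H_l\big(L_1,e^{-N(L-L_1)}y\big)\,\mathrm dL_1 .
\]
Then $X=\sum_{j\le l}y^jX_j$ is the required solution.

ii) We omit the stars. We first subtract a solution of $\cT_{\theta-1}Y=H$. After this we may assume that $H=e^{i\psi}H_0$ with $H_0$ real. Differentiating \eqref{prof1} gives
\begin{equation}\label{wpp}
w''=\psi'(w\psi'-y\rho).
\end{equation}
Since $w\psi'-y\rho\ne0$ near and beyond $y_\pm$, it follows that $\psi'=O(w_\flat)$. Put $Y=e^{i\psi}(A+iwB)$ with $A,B$ real. By \eqref{wpp}, the real and imaginary parts of $e^{-i\psi}\mathcal L(Y,\hat w)=H_0$ are
\begin{align}
\cT_{\theta-1}A-\frac w\rho(2\psi'A'+\psi''A)&=H_0+\frac1\rho(w^2B')',\label{tang}\\
\hat w&=-\cT_{\theta-1}(wB)-y\psi'A.\label{norm}
\end{align}
Choose a compact interval $J\subset(y_-,y_+)$ containing $P$ and $0$, such that $|2w\psi'/\rho|\le|y|/2$ outside $J$. Let $\zeta_J\in C_c^\infty(y_-,y_+)$ equal $1$ near $J$. Define
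\[
B(y_0)=0,\qquad B'=-\zeta_Jw^{-2}\int_{y_0}^y\rho H_0 .
\]
The right side of \eqref{tang} then vanishes near $J$, and we take $A=0$ there. Outside $J$, \eqref{tang} is a transport equation in $(L,y)$. Its characteristics leave $J$ and cross $I\setminus J$ in a bounded interval of $L$. Integrating along them gives $A=O(n^{-k})$. Finally \eqref{norm} gives $\hat w=O(n^{-k}w_\flat)$.

This construction has two further properties. If $H_0=0$ on $P$, then $A=B=0$ on $P$. If $H_0$ is $h^6$ times a function of $y$, then so are $A$, $B$ and $\hat w$.

iii) On $P$, which does not contain $0$, solve $(wB)''=\rho\psi_6$ and $(\theta_6-1+y\partial_y)A=w\psi_6$. Extend $A,B$ to functions in $C_c^\infty(y_-,y_+)$. Then $h^6(A,B)$ satisfies \eqref{tang} with $H_0=0$ on $P$. Remove the error outside $P$ by the construction in ii), and define $h^6w_6$ by \eqref{norm}.
\end{proof}

Let $y_1=|P|/8$. Fix a smooth $\varrho\ge0$ that vanishes exactly for $|y-y_0|\le2y_1$ and has exponential edges. We apply Lemma \ref{linear} iii) with
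\begin{equation}\label{psi6}
\tfrac12w_*\psi_6=(y-y_0)+\sgn(y-y_0)\varrho\qquad\text{on }P,
\end{equation}
and write $\psi_6=\psi[Z_6]$ on all of $I$. A triple $(U,Z,w)$ of functions of $(n,y)$ is an \emph{admissible state} if
\begin{equation}\label{adm}
U=U^\sharp+O(h^9),\qquad Z=Z_*+h^6Z_6+O(h^{10}),\qquad w=w_\flat+h^6w_6+O(h^{10}w_\flat).
\end{equation}
The state without the three error terms is the \emph{base state}. For $k\ge0$, two admissible states are \emph{$k$-close} if their difference is $n^{-k}\big(O(h^9),O(h^{10}),O(h^{10}w_\flat)\big)$.

Put $I_+=I$ and $I_-=I\setminus(y_0-y_1,y_0+y_1)$. For an admissible state, $\psi=\psi_*+h^6\psi_6+O(h^{10})$. Therefore $U'\asymp(U^\sharp)'$ is a weight on $I$, and $|\psi|\asymp|\psi_*|+h^6$ is a weight on $I_-$, where $\sgn\psi=\sgn(y-y_0)$. Between $k$-close states these two weights change by a factor $1+O(n^{-k}h^2)$.

\section{Elastic pulses}\label{S4}
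In this section we fix an admissible state and put $W=(U,Z')$. We measure length in units of $\lambda$, time in units of $\lambda n^{-2}$, $(u,\tau)$ in units of $n^2$, and $p$ in units of $n^4$. With $c=n^{-2}$, the unforced system \eqref{sys} becomes
\begin{equation}\label{scaled}
\partial_tu+u\cdot\nabla u+\nabla p=c\udiv\tau,\qquad\partial_t\tau+u\cdot\nabla\tau+c\lambda\beta\tau=2c\,\mathbb D(u),\qquad\udiv u=0 .
\end{equation}
The radius is now $\lambda^{-1}+y$, so every curvature term has a factor $\lambda$.

\subsection{The linear part}
There are two families of pulses, labelled $+$ and $-$ and defined for $y\in I_\pm$. Their central angles and orientations are
\[
\eta_*=\frac\psi2,\quad\iota=-1\quad\text{for }+,\qquad\qquad\eta_*=\frac\psi2-\frac\pi2\sgn\psi,\quad\iota=1\quad\text{for }-.
\]
In both cases $|\eta_*|<\pi/2$ and $-\iota e^{2i\eta_*}=e^{i\psi}$. Define $\eta(t,y)\in(-\frac\pi2,\frac\pi2)$ by $\tan\eta=\tan\eta_*-tU'$.

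In the frame $(e_\varphi,e_r)$, the pulse will have direction $\bk\approx\iota(\cos\eta,\sin\eta)$ and polarization $\bm\approx\iota(-\sin\eta,\cos\eta)$. To leading order its velocity is $a\bm$ and its stress is $-a(\bm\otimes\bk+\bk\otimes\bm)$. Thus $\tilde v=a\iota\cos\eta$, $\tilde U=-a\iota\sin\eta$ and $\tilde z=-iae^{2i\eta}$. The flux $\tilde v\tilde W$ is $a^2\Gamma$, where
\[
\Gamma=\big(-\sin\eta\cos\eta,\ \ ie^{i\psi}e^{2i(\eta-\eta_*)}\cos\eta\big).
\]
With the Euclidean product on $\R\times\mathbb C$, we define the growth rate and the gain by
\begin{equation}\label{G}
G=-\Gamma\cdot W'=U'\sin\eta\cos\eta+\rho\cos\eta\sin2(\eta-\eta_*),\qquad E=\exp\int_0^tG\,\mathrm dt .
\end{equation}
We also introduce the weights
\[
d=(\rho U'\cos^3\eta_*)^{-1/2},\qquad\varepsilon=\Big(\frac{U'}{\rho\cos\eta_*}\Big)^{1/2}.
\]
For the family $+$ we have $\cos\eta_*\asymp1$, and for the family $-$ we have $\cos\eta_*\asymp|\psi|\ge h^6/C$. By Lemma \ref{shear},
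\begin{equation}\label{deps}
1\le d\le n^{0.02},\qquad\varepsilon\le Ch^{1/2},\qquad\varepsilon_+\le Ch^{5/2},\qquad\varepsilon_+\le Ch^{7/2}\ \text{ near }P.
\end{equation}
Let $d^\sharp$ be the value of $d$ at the base state, and let $\Omega_\pm=\{y\in I_\pm,\ |t|\le2Ld^\sharp\}$. Put $\Xi=\Xi_0(t/(Ld^\sharp))$, where $\Xi_0\in C_c^\infty(-2,2)$ is even, nonnegative and equal to $1$ on $[-1,1]$.

\begin{lemma}\label{kelvin}
On $\Omega_\pm$ we have $E=e^{-t^2/d^2}(1+O(\varepsilon))$. There are a weight $\mathcal I\ge1$ and real functions $\fr_\pm$ such that, up to a flat error,
\begin{equation}\label{flux}
\int\Xi E\,\Gamma\,\mathrm dt=\mathcal I\,\Big(\fr_\pm,\ e^{i\psi}\Big(i-\frac{\fr_\pm U'}\rho\Big)\Big).
\end{equation}
Moreover
\begin{equation}\label{rpm}
\fr_+=-\sin\frac\psi2+\psi\,O(\varepsilon),\qquad\fr_-=\sgn\psi\,\cos\frac\psi2+O(\varepsilon|\psi|).
\end{equation}
\end{lemma}
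\begin{proof}
Put $\sigma=t/d$. Since powers of $L$ are ignored, $\sigma=O(1)$ on $\Omega_\pm$. We have $tU'=\varepsilon\sigma/\cos\eta_*$, and hence
\[
\tan(\eta-\eta_*)=-\frac{\varepsilon\sigma\cos\eta_*}{1-\varepsilon\sigma\sin\eta_*},\qquad\cos\eta=(1+O(\varepsilon))\cos\eta_* .
\]
As $d\rho\varepsilon\cos^2\eta_*=1$, this gives $dG=-2\sigma+O(\varepsilon)$ and the formula for $E$. In particular $E$ is flat where $\Xi\ne1$. Define
\[
\mathcal I=\int\Xi E\cos\eta\cos2(\eta-\eta_*)\,\mathrm dt,\qquad\fr=-\mathcal I^{-1}\int\Xi E\sin\eta\cos\eta\,\mathrm dt .
\]
Then $\mathcal I=\sqrt\pi\,d\cos\eta_*(1+O(\varepsilon))$ and $\fr=-\sin\eta_*+O(\varepsilon\cos\eta_*)$. These definitions give two of the three real components of \eqref{flux}. The third follows because
\[
W'\cdot\int\Xi E\,\Gamma\,\mathrm dt=-\int\Xi\,\partial_tE\,\mathrm dt=\int E\,\partial_t\Xi\,\mathrm dt
\]
is flat.

It remains to obtain the factor $\psi$ in the error for $\fr_+$. For the family $+$, the estimates above hold, with derivatives, when $\psi$ is regarded as an independent parameter in a compact subset of $(-\pi,\pi)$. At $\psi=0$, $\eta$ is odd in $t$ and $E$ is even, so $\fr_+=0$. The fundamental theorem of calculus in $\psi$ now gives \eqref{rpm}.
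\end{proof}

Next we divide $w$ between the two families. Fix a smooth $\zeta(y)\in[0,1]$ that vanishes near $\{\varrho=0\}$ and equals $1$ outside a compact subset of the interior of $P$. Put
\begin{equation}\label{wpm}
w_-=(1-\zeta)h^6\varrho+\zeta\,\frac{R^\sharp-\fr_+w}{\fr_--\fr_+},\qquad w_+=w-w_-,\qquad R=\fr_+w_++\fr_-w_- .
\end{equation}
Note that $w_-=0$ for $|y-y_0|\le2y_1$.

\begin{lemma}\label{split}
The functions $q_+=w_+$ and $q_-=w_-+\flat$ are bounded weights, and $R=R^\sharp+O(h^9)$. Between $k$-close states, $q_\pm$ change by $O(n^{-k}q_\pm)$ and $R$ changes by $O(n^{-k}h^{10})$.
\end{lemma}
\begin{proof}
By \eqref{rpm}, $\fr_--\fr_+=\sgn\psi\,(\cos\frac\psi2+|\sin\frac\psi2|)+O(h^{1/2})$. Away from $P$ we have $R^\sharp-\fr_+w=w(\sin\frac\psi2+O(h^2))$, because $R^\sharp=O(h^5w_\flat)$. Near $P$ we have $R_5=O(|\psi_*|+\flat)$, and so
\[
R^\sharp-\fr_+w=w_*\sin\frac{\psi_*}2+h^6\Big(R_6+\frac12w_*\psi_6\Big)+O\big(h(|\psi_*|+h^6)\big).
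\]
By \eqref{psi6}, the coefficient of $h^6$ equals $\sgn(y-y_0)\varrho$ on $P$. Consequently, on $\operatorname{supp}\zeta$, the quotient in \eqref{wpm} is a weight comparable to $w_\flat(|\psi_*|+h^6)$. Also $w_-\le(1-C^{-1})w$, since $\cos\frac\psi2$ is bounded below. This proves the assertions on $q_\pm$.

From \eqref{wpm},
\[
R-R^\sharp=(1-\zeta)\big(\fr_+w+(\fr_--\fr_+)h^6\varrho-R^\sharp\big),
\]
which is supported in $P$. On $P$, \eqref{psi6}, \eqref{deps} and \eqref{rpm} give
\begin{align*}
\fr_+w&=-h^6(y-y_0)-\sgn(y-y_0)h^6\varrho+O(h^9),\\
(\fr_--\fr_+)h^6\varrho&=\sgn(y-y_0)h^6\varrho+O(h^{12}),
\end{align*}
while $R^\sharp=-h^6(y-y_0)$. Thus $R=R^\sharp+O(h^9)$.

Between $k$-close states, $\psi$, $\rho$ and $w$ change by $O(n^{-k}h^{10})$. The shear $U'$ enters $R$ only through the error terms in \eqref{rpm}. These contribute $O(h^9)$ to $R$, and the relative change of $U'$ is $O(n^{-k}h^2)$. Hence $R$ changes by $O(n^{-k}h^{10})$.
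\end{proof}

\subsection{The nonlinear pulses}
Fix a family and define
\[
\fa=\Big(\frac{Nq_\pm E}{n\mathcal I}\Big)^{1/2},\qquad a_0=\sqrt2\,\fa\cos\vartheta,\qquad\ell=\frac14Nnh^5 .
\]
Then $\fa\le Cn^{-1/2}$ is a weight on $\Omega_\pm$, $2\partial_t\fa=G\fa$, and $Ld^\sharp\ll\ell$. The weight $\fa$ is flat where $\Xi\ne1$ and for $y\notin(y_-,y_+)$. For the family $-$ it is also flat for $|y-y_0|\le2y_1$. Let $\Xi_1$ be the product of $\Xi$ with a fixed cutoff in $y$, supported in the interior of $I_\pm$, such that $\fa$ is flat wherever $\Xi_1\neq1$.

We look for fields whose polar components are functions of $(t,y,\vartheta)$, to be evaluated at
\begin{equation}\label{phase}
\vartheta=n^{10}\Theta,\qquad\Theta=\iota\big(\lambda^{-1}\varphi+S(t,y)\big).
\end{equation}
For integer $n$ these fields are single-valued, and the mean in $\varphi$ equals the mean in $\vartheta$.

\begin{pro}\label{pulse}
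Let $W^{\rm in}=W+O(n^{-1})$. There exist a mean field $\bar W=W+O(n^{-0.9})$ on $\{y\in I,\ |t|\le2\ell\}$, a phase $S=O(n)$ on $\Omega_\pm$, and mean-zero fields $(\tilde u,\tilde\tau,\tilde p)=O(\fa)$ with the following properties.
\begin{enumerate}[i)]
\item The mean field plus $\Xi_1(\tilde u,\tilde\tau,\tilde p)$, with a suitable $\bar p$, solves \eqref{scaled} up to flat errors.
\item $\bar W(-\ell)=W^{\rm in}$ up to a flat error, and
\begin{equation}\label{incr}
\bar W(\ell)-W^{\rm in}=\frac Nn\Big\{\frac{h^5}2(s',iU')-\partial_y\Big[w_\pm\Big(\fr_\pm,\ e^{i\psi}\Big(i-\frac{\fr_\pm U'}\rho\Big)\Big)\Big]\Big\}+O(n^{-1.1}).
\end{equation}
\item If two states are $k$-close and the corresponding functions $W^{\rm in}-W$ differ by $O(n^{-k-1})$, then the remainders in \eqref{incr} differ by $O(n^{-k-1.1})$.
\end{enumerate}
\end{pro}
\begin{proof}
\emph{Step 1. The equations.} Put $\xi=\nabla\Theta=\iota((1+\lambda y)^{-1},S')$, $\bk=\xi/|\xi|$, $\bm=(-\bk_r,\bk_\varphi)$ and $\kappa=n^{10}|\xi|$. We impose the eikonal equation $\partial_t\Theta+\bar u\cdot\xi=-c|\xi|$, that is,
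\begin{equation}\label{eik}
\partial_tS=-\frac{\bar U}{1+\lambda y}-\iota c|\xi|,\qquad S|_{t=0}=S_0|_{t=0},\qquad S_0=\int\tan\eta_*\,\mathrm dy-tU .
\end{equation}
We write
\[
\tilde u=a\bm+\kappa^{-1}b\,\bk,\qquad\tilde\tau=-(a+g_1)(\bm\otimes\bk+\bk\otimes\bm)+g_2(\bk\otimes\bk-\bm\otimes\bm),
\]
where $a,b,g_1,g_2$ have mean zero. For the rest of the proof, $\nabla$ and $\partial_t$ act at fixed $\vartheta$. The material derivative is then $-c\kappa\partial_\vartheta+\mathcal D$, where $\mathcal D=\partial_t+u\cdot\nabla+b\,\partial_\vartheta$. Put
\[
\cN_1=\mathcal Du+\nabla p-c\udiv\tau,\qquad\cN_2=\mathcal D\tau+c\lambda\beta\tau-2c\,\mathbb D(u).
\]
System \eqref{scaled} becomes $\partial_\vartheta b+\udiv\tilde u=0$ together with
\[
\kappa\,\partial_\vartheta(c\tilde u+c\tilde\tau\bk-\tilde p\bk)=\cN_1,\qquad c\kappa\,\partial_\vartheta(\tilde\tau+\tilde u\otimes\bk+\bk\otimes\tilde u)=\cN_2 .
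\]
The trace of the last equation is the divergence condition again. Taking components along $\bm$ and $\bk$, we find that the oscillating parts of these equations are equivalent to
\begin{gather}
b=-\partial_\vartheta^{-1}\udiv\tilde u,\label{eqb}\\
\begin{gathered}
g_1=-\frac{\partial_\vartheta^{-1}\tilde\cN_1^{\bm}}{c\kappa},\qquad g_2=-\frac b\kappa+\frac{\partial_\vartheta^{-1}(\tilde\cN_2^{\bk\bk}-\tilde\cN_2^{\bm\bm})}{2c\kappa},\\
\tilde p=cg_2+\frac{cb-\partial_\vartheta^{-1}\tilde\cN_1^{\bk}}\kappa,
\end{gathered}\label{eqg}\\
\tilde\cN_1^{\bm}=\tilde\cN_2^{\bm\bk}.\label{eqa}
\end{gather}
Here $\partial_\vartheta^{-1}$ is the mean-zero primitive. For the mean field we impose the rescaled form of \eqref{mean}, with the quadratic means multiplied by $\Xi_1^2$. It reads
\begin{equation}\label{eqW}
\partial_t\bar W=c(\bar s',i\bar U')-\partial_y\big(\Xi_1^2\,\overline{\tilde v\tilde W}\big)+\lambda\mathcal C,\qquad\bar W(-\ell)=W^{\rm in},
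\end{equation}
where $\mathcal C=O(1)$ collects the curvature and damping terms.

\emph{Step 2. Solution to infinite order.} We apply Lemma \ref{borel} ii) in the class
\begin{equation}\label{class}
\begin{gathered}
\bar W-W=O(n^{-0.9}),\qquad S-S_0=O(n^{-0.8}),\qquad a-a_0=O(n^{-0.2}\fa),\\
b=O(n^{0.1}\fa),\qquad g_1,g_2,\tilde p=O(n^{-7}\fa).
\end{gathered}
\end{equation}
In this class $\bk=\iota(\cos\eta,\sin\eta)+O(n^{-0.8})$, $(c\kappa)^{-1}=O(n^{-8})$, and $\tilde u,\tilde\tau,\tilde\cN_1,\tilde\cN_2=O(\fa)$. Hence the right side of \eqref{eqb} is $O(\fa)$, and those of \eqref{eqg} are $O(n^{-8}\fa)$.

Integrating \eqref{eqW} and \eqref{eik} in time and using \eqref{deps}, we get the new values
\begin{align*}
\bar W-W&=O(n^{-1}+c\ell+dn^{-1}+\lambda\ell)=O(n^{-0.98}),\\
S-S_0&=O\big(d(n^{-0.9}+ch^{-6}+\lambda)\big)=O(n^{-0.88}).
\end{align*}

We turn to \eqref{eqa}. Since $\bm$ and $\bk$ are orthonormal, the terms containing $\partial_t(a\bm)$ and $\partial_t(a(\bm\otimes\bk+\bk\otimes\bm))$ contribute exactly $2\partial_ta$ to $\tilde\cN_1^{\bm}-\tilde\cN_2^{\bm\bk}$. The terms in which $a\bm\cdot\nabla$ falls on the mean field contribute
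\[
a\Big[\big((\bm\cdot\nabla)\bar u\big)^{\bm}-\big((\bm\cdot\nabla)\bar\tau\big)^{\bm\bk}\Big]=a\big(\Gamma\cdot W'+O(n^{-0.8})\big).
\]
The terms quadratic in the oscillation are $O(n^{0.1}\fa^2)$. Since $\bar v=0$, the terms containing $\bar u\cdot\nabla$ are $O(\lambda\fa)$. Every other term contains $c$, $\kappa^{-1}$, $g_1$, $g_2$ or $\tilde p$, and is $O(n^{-2}\fa)$. By \eqref{G}, equation \eqref{eqa} therefore takes the form $2\partial_ta-Ga=\mathcal E$ with $\mathcal E=O(n^{-0.4}\fa)$. We solve it by
\[
a-a_0=\frac\fa2\int_0^t\frac{\mathcal E}\fa\,\mathrm dt=O(n^{-0.38}\fa).
\]

Each new value improves on \eqref{class} by a factor $n^{-0.08}$ at least, and the same bounds apply to differences. Lemma \ref{borel} ii) gives a solution up to flat errors. Multiplying the oscillation by $\Xi_1$ changes it by a flat function. This proves i).

\emph{Step 3. The increment.} By \eqref{class}, $\overline{\tilde v\tilde W}=\fa^2\Gamma+O(n^{-0.2}\fa^2)$. The time integral of the error is $O(n^{-1.18})$. Also $2\ell c=Nh^5/(2n)$. Integrating \eqref{eqW} over $[-\ell,\ell]$ and using \eqref{flux}, we obtain \eqref{incr}.

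Under the assumptions of iii), the weights $d$, $E$, $\mathcal I$, $q_\pm$ and $\fa$ change by factors $1+O(n^{-k})$, while $\Omega_\pm$ and $\Xi_1$ do not change. The two maps of Step 2 thus differ by $n^{-k}$ times the bounds in \eqref{class}. By Lemma \ref{borel} ii), so do the two solutions. The computation just made then gives iii).
\end{proof}

\section{Finite-time blow-up}\label{S5}
We return to the variables of \eqref{sys}. Fix $T\in\R$ for the moment, and for large integers $n$ put
\[
\Delta_n=\frac{N\lambda h^5}n,\qquad t_n=T-\sum_{j\ge n}\Delta_j .
\]
Then $n^{N+1/200}(T-t_n)$ tends to a positive constant $C_*$. In the units of Section \ref{S4}, the interval $[t_n,t_{n+1}]$ has length $4\ell$. On its first half we place a pulse of the family $+$, with $W^{\rm in}=W$. On its second half we place a pulse of the family $-$, whose $W^{\rm in}$ is the outcome of the first pulse. Both pulses are built from the same admissible state. Let $W^{\rm out}$ be the outcome of the second pulse.

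\subsection{Matching of consecutive pulses}
\begin{lemma}\label{match}
There is an admissible state such that, up to a flat error,
\begin{equation}\label{matching}
(1+\tfrac1n)^2\,W(n+1,y)=W^{\rm out}\big(n,(1+\tfrac1n)^{-N}y\big),\qquad y\in I.
\end{equation}
\end{lemma}
\begin{proof}
By Taylor's formula,
\[
(1+\tfrac1n)^2W(n+1,y)-W\big(n,(1+\tfrac1n)^{-N}y\big)=\tfrac Nn\cT_\theta W+O(n^{-2}).
\]
We add \eqref{incr} for the two families and integrate the stress component in $y$. It follows that \eqref{matching} holds if
\begin{align*}
\mathcal E_1&:=\cT_\theta U+R'-h^5s'+\mathcal R_1,\\
\mathcal E_2&:=\cT_{\theta-1}Z+iwe^{i\psi}-e^{i\psi}\frac{RU'}\rho-ih^5U+\mathcal R_2
\end{align*}
are flat. Here $\mathcal R_1,\mathcal R_2=O(n^{-0.1})=O(h^{100})$. By Proposition \ref{pulse} iii), they change by $O(n^{-k}h^{100})$ between $k$-close states.

At the base state, \eqref{Usharp} and Lemma \ref{split} give $\mathcal E_1=O(h^9)$. By \eqref{prof} and Lemma \ref{linear} iii), the first two terms of $\mathcal E_2$ add up to $O(h^{12})$. Since $R,U=O(h^5)$, we get $\mathcal E_2=O(h^{10})$.

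Suppose now that an admissible state has $\mathcal E_1=O(n^{-k}h^9)$ and $\mathcal E_2=O(n^{-k}h^{10})$. Use Lemma \ref{linear} to solve
\[
\cT_\theta\hat U=-\mathcal E_1,\qquad\mathcal L(\hat Z,\hat w)=-\mathcal E_2,
\]
and add $(\hat U,\hat Z,\hat w)$ to the state. The new state is admissible and $k$-close to the old one.

The new $\mathcal E_1$ consists of the changes in $R'$, $h^5s'$ and $\mathcal R_1$. It is $O(n^{-k}h^{10})$ by Lemma \ref{split}. In the new $\mathcal E_2$, the change in $iwe^{i\psi}$ differs from its linearization at $(Z_*,w_*)$ by $O(n^{-k}h^{16})$. The last three terms change by $O(n^{-k}h^{14})$. So both errors have gained a factor $h$.

We repeat this step and sum the corrections by Lemma \ref{borel} i). For every $k$, the resulting state is $k$-close to all sufficiently late iterates. Its errors are therefore flat.
\end{proof}

\subsection{An approximate solution in the plane}
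Let $n_0$ be a large integer. A function on $\R^2\times[t_{n_0},T)$ is now called \emph{flat} if each of its space-time derivatives is bounded by $C_k(T-t)^k$ for every $k$. It is called \emph{moderate} if each derivative is bounded by some power of $(T-t)^{-1}$. The changes of units and the substitution \eqref{phase} cost only powers of $n$. Hence flat functions in the earlier sense give flat functions in this sense.

\begin{lemma}\label{approx}
There are smooth $(u,\tau,p)$ on $\R^2\times[t_{n_0},T)$, with $\udiv u=0$ and with $(u,\tau)$ moderate and supported in $\{|r-1|\le\frac12\}$, such that
\[
F_1=\partial_tu+u\cdot\nabla u+\nabla p-\udiv\tau,\qquad F_2=\partial_t\tau+u\cdot\nabla\tau+\beta\tau-2\mathbb D(u)
\]
are flat and supported in the same annulus. The pair $(u,\tau)$ extends smoothly to $t=T$ for $r\ne1$. For $t\in[t_n,t_{n+1}]$,
\begin{equation}\label{lower}
\|u(t)\|_{L^\infty}\ge C^{-1}n^2h^5,\qquad\|\tau(t)\|_{L^\infty}\ge C^{-1}n^2 .
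\end{equation}
\end{lemma}
\begin{proof}
We use the state of Lemma \ref{match}. Choose intervals $[y_-,y_+]\Subset I_1\Subset I_2\Subset I$. We may assume that the cutoffs $\Xi_1$ are supported in the interior of $I_1$. Put $\Lambda(t)=((T-t)/C_*)^{N/(N+1/200)}$. Then $\Lambda/\lambda\to1$ uniformly on $[t_n,t_{n+1}]$, and $\mathrm d\Lambda/\mathrm dt\to-\infty$.

\emph{Step 1. Gluing in time.} By \eqref{matching}, the mean fields of consecutive pulses agree up to a flat error at the junction time. In the units of Section \ref{S4}, both are defined within a time $\ell/2$ of the junction. There the oscillations vanish, and both solve $\mathcal P\bar W=0$ up to flat errors. By \eqref{eqW}, integrating the equation for their difference gains a factor $c\ell+\lambda\ell\le n^{-1}$ at the cost of one derivative. Repeating this shows that the difference is flat.

A partition of unity in time therefore gives a smooth mean field $W^{\rm g}$ on $\{r-1\in\Lambda(t)I_2\}$, and only flat errors are added. Outside the set $\mathcal K=\{r-1\in\Lambda(t)I_1\}$ there is no oscillation, and $\mathcal PW^{\rm g}$ is flat.

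\emph{Step 2. Extension in space.} Let $\zeta_1$ be a cutoff in $(r-1)/\Lambda(t)$, equal to $1$ near $I_1$ and supported in the interior of $I_2$. Let $W^{\rm e}$ be the exact solution of the one-dimensional problem
\[
\mathcal PW^{\rm e}=\zeta_1\mathcal PW^{\rm g},\qquad W^{\rm e}=\zeta_1W^{\rm g}\quad\text{at }t=t_{n_0}.
\]
If $n_0$ is large, both sides of $\mathcal K$ move inwards faster than the characteristic speed $1$. Hence $W^{\rm e}=W^{\rm g}$ in $\mathcal K$, and $W^{\rm e}$ is supported in $|r-1|\le\frac12$.

A backward characteristic from a point outside $\mathcal K$ meets only a bounded source until it reaches $\mathcal K$ or the initial line. So $m(t)=\sup_{[t_{n_0},t]}\|W^{\rm e}\|_{L^\infty}$ satisfies
\[
m(t)\le Cn^2+C\int_{t_{n_0}}^t(m+m^2)\,\mathrm dt,\qquad t\le t_{n+1},
\]
with $C$ independent of $n_0$. Since $\sum_{n\ge n_0}n^2\Delta_n$ is small, a continuity argument gives $m(t)\le2Cn^2$. Thus $W^{\rm e}$ exists on $[t_{n_0},T)$, and $\int^Tm\,\mathrm dt<\infty$.

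Differentiating the equation and applying Gronwall's inequality shows that $W^{\rm e}$ is moderate. Apply the same argument in a small backward cone whose top lies on $\{t=T\}$, away from $r=1$. The source is flat there, so all derivatives of $W^{\rm e}$ stay bounded in the cone.

\emph{Step 3. The full fields.} Add the cut-off oscillations to $W^{\rm e}$. The resulting velocity has flat divergence. We replace $\tilde U$ by the mean-zero solution of $\partial_\varphi\tilde U=-\partial_r(r\tilde v)$. This is a flat change, and it gives $\udiv u=0$ exactly. We choose the radial function $\bar p$ so that the mean of $F_1\cdot e_r$ vanishes. It is constant inside and outside the annulus.

The errors $F_1,F_2$ are flat in $\mathcal K$ by Proposition \ref{pulse} and Step 1, and flat outside $\mathcal K$ by Step 2. In $\mathcal K$, the angular means of $U$ and $z$ are $n^2(h^5U_5+O(h^6))$ and $n^2(Z_*'+O(h^6))$. This gives \eqref{lower}.
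\end{proof}

\subsection{Removal of the error in the constitutive law}
The integral $\int^t\|\nabla u\|_{L^\infty}$ grows like a power of $n$. A direct Gronwall estimate would therefore not preserve flatness under transport by $u$. We use instead that the waves pass through the fluid very quickly, so that they hardly displace it.

\begin{lemma}\label{transport}
There is a flat symmetric tensor $e$, supported in $\{|r-1|\le\frac12\}$, such that $\partial_te+u\cdot\nabla e+\beta e=F_2$.
\end{lemma}
\begin{proof}
\emph{Step 1. Straightening one pulse.} We use the notation of Proposition \ref{pulse} and the coordinates $(\lambda^{-1}\varphi,y)$. In these coordinates the velocity is $\mathbf v=(u\cdot e_\varphi/(1+\lambda y),\ u\cdot e_r)$. We look for a map $\Psi=\mathrm{id}+\Pi(t,y,\vartheta)$, with $\Pi$ of mean zero, that carries $\mathbf v$ to a field $V(t,y)$ independent of the angle. The condition is
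\[
-c\kappa\,\partial_\vartheta\Pi+\mathcal D\Pi+\mathbf v=V(t,y+\Pi_2).
\]
Put $\mathcal G=\mathcal D\Pi-V(t,y+\Pi_2)+V(t,y)$, where the shifted term is understood as its asymptotic Taylor series in $\Pi_2$. The condition becomes
\[
\Pi=(c\kappa)^{-1}\partial_\vartheta^{-1}(\tilde{\mathbf v}+\tilde{\mathcal G}),\qquad V-\bar{\mathbf v}=\bar{\mathcal G}.
\]
Lemma \ref{borel} ii) applies in the class $\Pi=O(n^{-7}\fa)$, $V-\bar{\mathbf v}=O(n^{-6}\fa)$, with a gain $n^{-1}$. The solution satisfies $\Pi,\mathcal G=O(n^{-8}\fa)$. We multiply $\Pi$ and $V-\bar{\mathbf v}$ by $\Xi_1$, which is a flat change.

With $\hat\xi=\iota(1,S')$ we have $D\Psi=\mathrm{Id}+n^{10}\partial_\vartheta\Pi\otimes\hat\xi+\partial_y\Pi\otimes(0,1)$. Since $\hat\xi\cdot\tilde{\mathbf v}=\xi\cdot\tilde u=n^{-10}b$, we find $n^{10}\hat\xi\cdot\partial_\vartheta\Pi=O(n^{-6})$. The term of $\det D\Psi$ that is quadratic in $\Pi$ is $O(n^{10}n^{-16})$. Hence $\det D\Psi=1+O(n^{-6})$.

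Thus $\Psi$ is a local diffeomorphism equal to the identity outside a compact subset of the annulus, and so it is a diffeomorphism of $\R^2$. All derivatives of $\Psi$ and $\Psi^{-1}$ are bounded by powers of $n$.

\emph{Step 2. Global coordinates.} Return to the original variables. Extend $\Psi$ by the identity, and $V$ by the mean velocity $\bar u$, outside the pulses. We obtain diffeomorphisms $\Psi_t$ and a rotation-invariant field $V$ such that $\Psi^{\pm1}-\mathrm{id}$ and $V$ are moderate and $(\partial_t+u\cdot\nabla)\Psi-V\circ\Psi$ is flat.

Since $\bar v=0$, the radial component of $V$ comes only from the corrections $V-\bar{\mathbf v}$. Therefore
\[
\int_{t_{n_0}}^T\|\partial_rV_r\|_{L^\infty}\,\mathrm dt\le C\sum_nn^{-5}<\infty .
\]
Let $Y_t$ be the flow of $V$ starting at $t_{n_0}$. Its radial part solves $\mathrm dr/\mathrm dt=V_r(t,r)$. By Gronwall's inequality, the first derivative of this part is bounded above and below, and its higher derivatives are moderate. The angle is then found by integrating $V_\varphi/r$. Hence $Y^{\pm1}-\mathrm{id}$ is moderate.

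Consequently $A_t=Y_t^{-1}\circ\Psi_t$ is the identity outside the annulus, $A^{\pm1}-\mathrm{id}$ is moderate, and $(\partial_t+u\cdot\nabla)A=B\circ A$ with $B$ flat.

\emph{Step 3. Conclusion.} Write $e=e_1\circ A$ in Cartesian components. The equation becomes
\[
\partial_te_1+B\cdot\nabla e_1+\beta e_1=F_2\circ A^{-1}.
\]
Both $B$ and the right side are flat, so they extend smoothly by zero to $t\ge T$. The solution that vanishes for $t\ge T$ is smooth across $t=T$ and is supported in the annulus. It is therefore flat, and so is $e$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
Take $(u,\tau,p)$ from Lemma \ref{approx} and $e$ from Lemma \ref{transport}. Then $(u,\tau-e,p)$ solves \eqref{sys} exactly, with
\[
F=F_1+\udiv e .
\]
This force is flat and supported in the annulus, so it extends smoothly by zero to $t\ge T$. Choose an initial time $t_*<T$ so close to $T$ that the $C^k$ norm of $F$ on $[t_*,\infty)$ is as small as required. Move $t_*$ to $0$ and undo the normalization of Section \ref{S2}. The data at $t_*$ are smooth and compactly supported.

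The $L^2$ bound follows from the energy identity
\[
\frac12\frac{\mathrm d}{\mathrm dt}\big(\alpha\|u\|_{L^2}^2+K\|\tau\|_{L^2}^2\big)+\beta K\|\tau\|_{L^2}^2=\alpha\int F\cdot u\,\mathrm dx
\]
for \eqref{OB}. The other assertions in i) follow from Lemma \ref{approx} and the flatness of $e$. Since $T-t\asymp n^{-N-1/200}$ on the $n$-th interval, \eqref{lower} gives \eqref{rate} with $\gamma=(2-\frac1{200})/(N+\frac1{200})$.

Finally, the $L^2$ estimate for the difference of two solutions shows that any solution in $L^\infty(0,T;H^s)$, $s>2$, with the same data and force coincides with ours on $[0,T)$. Such a solution would be bounded, contradicting \eqref{rate}. The proof of Theorem \ref{main} is complete.\qed

\end{document}
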